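\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,geometry}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\e}{\varepsilon}
\newcommand{\f}{\varphi}
\newcommand{\p}{\psi}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\an}{\mathrm{an}}
\newcommand{\FS}{\mathrm{FS}}
\newcommand{\ddc}{\mathrm{dd^c}}
\newcommand{\jj}{\mathrm{J}}
\newcommand{\en}{\mathrm{E}}
\newcommand{\ten}{\widetilde{\mathrm{E}}}
\newcommand{\ff}{\mathrm{F}}
\newcommand{\ld}{\mathrm{A}}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\MA}{MA}
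\DeclareMathOperator{\CPSH}{CPSH}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dlog}{dlog}

\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{defi}[prop]{Definition}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}

\title{Non-Archimedean metrics of constant scalar curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $(X,L)$ be a smooth, uniformly K-stable polarized variety over a nontrivially valued non-Archimedean field of residue characteristic zero. We prove that its non-Archimedean Mabuchi functional is coercive and has a minimizer, and that every minimizer is a continuous plurisubharmonic metric. These metrics govern one-parameter degenerations of cscK manifolds with finite automorphism group. They determine the growth rate of the minimal K-energy, and after a ground field extension they arise as uniform limits of the rescaled cscK potentials.
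\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

The existence of constant scalar curvature K\"ahler (cscK) metrics on a given polarized manifold is now well understood. When the automorphism group is finite, it is equivalent to the coercivity of the Mabuchi K-energy~\cite{CC,BDL20}, and also to uniform K-stability~\cite{BJ25,DZ25,Tru}. Much less is known about these metrics when the manifold degenerates. For K\"ahler--Einstein metrics one can use Ricci curvature bounds and the Minimal Model Program, but neither produces a limit for a general polarization.

In~\cite{BJ23}, Boucksom and Jonsson attach a \emph{free energy} to any smooth projective Berkovich space in characteristic zero. Over a trivially valued field, this functional encodes K-stability. Over $\C((t))$, it is a version of the CM degree of the fillings of a degeneration, and minimizing it amounts to looking for a best possible limit, in the spirit of~\cite{WX,Oda}. The purpose of this article is to solve this minimization problem. For a uniformly K-stable variety, we
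\begin{itemize}
\item prove that the free energy is coercive and attains its infimum;
\item show that each minimizer is the Monge--Amp\`ere measure of a continuous metric;
\item obtain such metrics as limits of degenerating cscK metrics.
\end{itemize}

\subsection*{The general setup}
In this paper, a \emph{non-Archimedean field} is complete, nontrivially valued, and of residue characteristic $0$. Let $(X,L)$ be a smooth, geometrically connected, polarized projective variety over such a field $k$. Fix reference metrics on $L$ and $K_X$, with curvature forms $\om\ge0$ and $\theta$. On the space $\cM^1$ of probability measures on $X^\an$ of finite energy $\jj(\mu)$, the free energy is given, up to a constant, by
$$
\ff(\mu)=\Ent(\mu)+\jj^\theta(\mu).
$$
Here $\Ent(\mu)=\int\ld\,\mu$ is the integral of the log discrepancy function $\ld$ defined by the Temkin metric, and $\jj^\theta$ is the twisted energy. The \emph{coercivity threshold} $\sigma(X,L)$ is the supremum of all $\sigma\in\R$ such that $\ff-\sigma\jj$ is bounded below, and $\ff$ is \emph{coercive} if $\sigma(X,L)>0$.

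The same definitions apply over $\C$, with the usual entropy. In that case $\ff\circ\MA$ is the K-energy, and the minimizers of $\ff$ are the volume forms of cscK metrics~\cite{CC}. We accordingly say that a continuous psh metric on $L^\an$ is a \emph{non-Archimedean cscK metric} if its Monge--Amp\`ere measure minimizes $\ff$.

A \emph{complex form} $(X_\C,L_\C)$ of $(X,L)$ is obtained by descending $(X,L)$ to a countable subfield of $k$, and embedding that subfield in $\C$, with no regard to absolute values. We call $(X,L)$ \emph{stable} if some complex form has coercive K-energy. By the results quoted above, this means that the complex form is uniformly K-stable. Only the analytic formulation is used in the proofs.

\subsection*{Existence and regularity}
Our main result is as follows.

\begin{thmA} Assume that $(X,L)$ is stable. Then:
\begin{itemize}
\item[(i)] the free energy is coercive, and attains its infimum on $\cM^1$;
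\item[(ii)] each minimizer is the Monge--Amp\`ere measure of a continuous psh metric on $L^\an$, and $\ld$ is bounded on its support;
\item[(iii)] the minimal value does not change under ground field extension.
\end{itemize}
In particular, $(X,L)$ carries a non-Archimedean cscK metric.
\end{thmA}

No extension of $k$ is needed in (i). Uniqueness fails in general: when $K_X$ is trivial, every measure of finite energy on the essential skeleton is a minimizer.

Theorem~A can be viewed as a form of the existence half of the valuative criterion of properness for the moduli problem of K-stable varieties, with a metric in place of a model. For $L=K_X$ and $L=-K_X$, optimal models are provided by stable reduction~\cite{WX} and by the properness of K-moduli~\cite{LXZ}, respectively. For an arbitrary polarization, we are not aware of an earlier existence result. We do not claim that the metric comes from a model.

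The coercivity statement has a sharp form, which includes a converse.

\begin{thmB} For every $(X,L)$ over $k$ and every complex form, we have $\sigma(X,L)\ge\sigma(X_\C,L_\C)$. Equality holds after a suitable extension of $k$.
\end{thmB}

Thus $(X,L)$ is stable iff its free energy is coercive over every non-Archimedean extension of $k$. This is a counterpart, for nontrivial absolute values, of the Yau--Tian--Donaldson correspondence of~\cite{BJ25,DZ25}.

\subsection*{Degenerations of cscK metrics}
Suppose now that $(X,L)$ is defined over the field $\C(\{t\})$ of meromorphic germs. It then defines a family $(X_t,L_t)_{0<|t|\ll1}$ of polarized complex manifolds, as well as a Berkovich space over $\C((t))$, where $|t|=e^{-1}$. We use the algebraic reference metrics of~\S\ref{sec:metrics} on both. They provide a K\"ahler form $\om_t$, a volume form $\mu_{\rho_t}$ and a free energy $\ff_t$ on $X_t$. Set $s_t:=\log|t|^{-2}$.

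\begin{thmC} Assume that each $(X_t,L_t)$ has finite automorphism group and admits a cscK metric $\om_t+\ddc\p_t$, normalized by $\sup\p_t=0$. Then, as $t\to0$:
\begin{itemize}
\item[(i)] $\sup|\p_t|\le Cs_t$ and $\MA(\p_t)\le|t|^{-C}\mu_{\rho_t}$ for a constant $C$;
\item[(ii)] $s_t^{-1}\min\ff_t$ converges to the minimum of the free energy over $\C((t))$;
\item[(iii)] along any ultrafilter on a sequence $t_j\to0$, the functions $s_t^{-1}\p_t$ converge uniformly to the potential of a non-Archimedean cscK metric on $X_\Om^\an$, where $\Om\supset\C((t))$ is the corresponding Robinson field.
\end{itemize}
\end{thmC}

Ultrafilters are always non-principal, and the convergence in (iii) is defined in~\S\ref{sec:real}. No assumption is made on a central fiber. If the minimizer is unique over every extension of $\C((t))$, then (iii) yields convergence as $t\to0$ in the usual hybrid space. Up to a term depending only on the reference metrics, $\min\ff_t$ is a potential of the Weil--Petersson form~\cite{FS}, so (ii) identifies the Lelong number of this potential at the puncture.

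For Calabi--Yau degenerations, the limits of the volume forms and of the potentials were determined in~\cite{BJ17} and~\cite{LiY}. The volume forms in the canonically polarized case are treated in~\cite{PS}.

\subsection*{Strategy of proof}
We realize $X$, after a field extension, as the limit of a sequence of complex manifolds $X_j$. The central result is that the rescaled free energies of the $X_j$ converge to that of $X$ in the variational sense, and that sequences of bounded entropy converge in energy (Theorems~\ref{thm:compact} and~\ref{thm:recovery}). This relies on the fact that the constants in the H\"older estimates of~\cite{BJ23} depend only on the dimension.

A given Berkovich space has many realizations, and comparing two of them transfers coercivity from one complex manifold to a whole degenerating family. This produces minimizers over a large field. Geodesic convexity then selects a minimizer that is fixed by all field automorphisms, and we prove that it descends.

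Several ingredients are adapted from earlier work. Robinson fields were used to study degenerating rational maps in~\cite{Luo,FG}. The control of energy by entropy through Demailly's approximation~\cite{Dem92} is related to~\cite{LiC,Zha}, and the regularization of entropy by Aubin--Yau equations to~\cite{DZ25,DZ26}. The a priori estimates of~\S\ref{sec:apriori} are scale-invariant versions of arguments of Guedj--Lu~\cite{GL} and Chen--Cheng~\cite{CC}.

\subsection*{Structure of the paper}
\begin{itemize}
\item Section~\ref{sec:prelim} fixes conventions and states the results that we quote.
\item Section~\ref{sec:limits} describes Berkovich spaces as limits of complex manifolds, and proves a Laplace principle for the Temkin metric.
\item Section~\ref{sec:estimates} establishes uniform estimates on these complex manifolds.
\item Section~\ref{sec:conv} proves the convergence of the free energy and the transfer of coercivity.
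\item Section~\ref{sec:min} constructs and studies minimizers over a Robinson field.
\item Section~\ref{sec:descent} deals with descent, and completes the proofs of Theorems~A, B and~C.
\end{itemize}

\section{The free energy}\label{sec:prelim}
In this section, $(X,L)$ is a smooth, geometrically connected, polarized projective variety of dimension $n\ge1$, over $\C$ or over a non-Archimedean field $k$. We write $x\lesssim y$ if $x\le C_ny$ with $C_n$ depending only on $n$.

\subsection{Metrics}\label{sec:metrics}
We use additive notation for line bundles and metrics. A \emph{Fubini--Study metric} on a line bundle $M$ is defined by finitely many sections $\tau_l$ of some $mM$ without common zeros, as
$$
\tfrac1m\log\max_l|\tau_l|\quad\text{over }k,\qquad\tfrac1m\log\sum_l|\tau_l|^2\quad\text{over }\C.
$$
Over $\C$ we set $\ddc=\frac{i}{2\pi}\partial\bar\partial$. Over $k$, a \emph{PL function} is a difference of two Fubini--Study metrics on the same line bundle. PL functions form a dense $\Q$-linear subspace of $C^0(X^\an)$, stable under max.

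Pick $a\ge1$ such that both $aL\pm K_X$ are very ample, and let $\chi_\pm$ be the Fubini--Study metrics defined by bases of $H^0(X,aL\pm K_X)$. We equip $L$ with the metric $\chi:=(\chi_++\chi_-)/2a$, and $K_X$ with the metric $\rho:=(\chi_+-\chi_-)/2$. Their curvature forms satisfy
\begin{equation}\label{equ:bounded}
\pm\theta\le a\om.
\end{equation}
Other reference metrics would change $\ff$ by a constant, and leave $\sigma(X,L)$ unchanged~\cite[\S5]{BJ23}. A \emph{field of definition} means one for $X$, $L$ and the two bases.

Over $\C$, we denote by $\cH$ the set of smooth $\om$-psh functions, and call $\f\in\cH$ a \emph{K\"ahler potential} if $\om_\f:=\om+\ddc\f>0$. Over $k$, we denote by $\cH$ the set of functions $\f$ such that $\chi+\f$ is a Fubini--Study metric. Its uniform closure $\CPSH$ is the space of continuous $\om$-psh functions, and contains all $\om$-psh test functions of~\cite{BJ23}. The Monge--Amp\`ere operator $\MA(\f):=(L^n)^{-1}\om_\f^n$ extends continuously to $\CPSH$~\cite{BE}, where it is injective modulo constants~\cite{YZ}. We set $\mu_\om:=\MA(0)$.

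\subsection{Energy}\label{sec:energy}
Let $\en$ be the primitive of $\MA$ with $\en(0)=0$. It is concave and increasing. For a probability measure $\mu$ and $\f\in\cH$, set
$$
\jj(\mu):=\sup_{\f\in\cH}\Big\{\en(\f)-\int\f\,\mu\Big\},\qquad\jj(\mu,\f):=\jj(\mu)+\int\f\,\mu-\en(\f)\ge0.
$$
Note that $\jj(\mu,\cdot)$ is convex, and $2$-Lipschitz for the sup norm. A sequence $(\f^i)$ is \emph{maximizing} for $\mu\in\cM^1=\{\jj<\infty\}$ if $\jj(\mu,\f^i)\to0$. Set also
$$
T:=\sup_{\f\in\cH}\Big\{\sup\f-\int\f\,\mu_\om\Big\}<\infty,\qquad\ten(f):=\sup\{\en(\f)\mid\f\in\cH,\ \f\le f\}
$$
for $f$ continuous, and $\alpha:=2^{-n}$. The following facts are proved in~\cite[\S\S2.3--2.6 and \S4.1]{BJ23}.

\begin{itemize}
\item[(E1)] There is a complete quasi-metric $\delta$ on $\cM^1$ with $\delta(\mu,\MA(\f))=\jj(\mu,\f)$. It satisfies $\delta(\mu,\nu)\lesssim\delta(\nu,\mu)$ and $\delta(\mu,\nu)\lesssim\delta(\mu,\mu')+\delta(\mu',\nu)$. Convergence for $\delta$ means weak convergence together with convergence of $\jj$, and $\delta$ is continuous.
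\item[(E2)] The twisted energy $\jj^\theta\colon\cM^1\to\R$ satisfies $\jj^\theta(\MA(\f))=\frac{d}{dt}\big|_{t=0}\en_{\om+t\theta}(\f)$. We have $|\jj^\theta|\lesssim a(\jj+T)$, and
$$
|\jj^\theta(\mu)-\jj^\theta(\nu)|\lesssim a\,\delta(\mu,\nu)^\alpha\big(\jj(\mu)+\jj(\nu)+T\big)^{1-\alpha}.
$$
\item[(E3)] If $\mu$, $\nu$, $\MA(\f)$ and $\MA(\p)$ have energy at most $R$, then
$$
\Big|\int(\f-\p)(\mu-\nu)\Big|\lesssim\jj(\MA(\p),\f)^\alpha R^{1-\alpha}.
$$
\item[(E4)] We have $\ten(f)=\inf_\mu\{\jj(\mu)+\int f\mu\}$. If $f$ is PL and $\e>0$, there exists $\f\in\cH$ with $\f\le f$ and $\int(f-\f)\MA(\f)\le\e$ (orthogonality).
\end{itemize}

\subsection{Entropy}
Over $\C$, write $|\eta|^2:=i^{n^2}\eta\wedge\bar\eta$ for a holomorphic $n$-form $\eta$. The metric $\rho$ defines the volume form $\mu_\rho:=|\eta|^2/|\eta|_\rho^2$, and $\Ent(\mu):=\int\log(\mu/\mu_\rho)\,\mu$ satisfies
\begin{equation}\label{equ:Gibbs}
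\int f\,\mu\le\Ent(\mu)+\log\int e^f\mu_\rho.
\end{equation}

Over $k$, the Temkin metric on $K_X$ is induced by the largest seminorm on differentials such that $\|dg\|\le|g|$ for all functions $g$~\cite{Tem}. Its difference with $\rho$ is thus the function
\begin{equation}\label{equ:A}
\ld(x)=\ld_k(x):=\sup_g\log|\dlog g|_\rho(x),\qquad\dlog g:=\frac{dg_1}{g_1}\wedge\dots\wedge\frac{dg_n}{g_n},
\end{equation}
where $g$ ranges over $n$-tuples of invertible regular functions on Zariski open sets $U$ with $x\in U^\an$. We only use this formula.

The function $\ld\colon X^\an\to\R\cup\{+\infty\}$ is lsc, hence bounded below, and $\Ent(\mu):=\int\ld\,\mu$ is the supremum of $\int f\mu$ over PL functions $f\le\ld$. If $k'/k$ is an extension, then $\ld_k\le\ld_{k'}$, where functions on $X^\an$ are pulled back to $X_{k'}^\an$. Moreover,
\begin{equation}\label{equ:Ainf}
\ld\equiv+\infty\text{ on }Z^\an\text{ for any closed subvariety }Z\subsetneq X.
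\end{equation}
Indeed, near $x\in Z^\an$ there are \'etale coordinates with $z_1(x)=0$ and $z_2,\dots,z_n$ invertible, and we can take $g=(z_1+c,z_2,\dots,z_n)$ with $c\to0$ in $k^\times$.

In both settings, we set $\ff:=\Ent+\jj^\theta$. It is lsc on $\cM^1$.

\subsection{Results from K\"ahler geometry}\label{sec:Kahler}
Over $\C$, a \emph{volume form} in $\cM^1$ means a smooth positive one, i.e.\ by Yau's theorem the measure $\MA(\p)$ of a K\"ahler potential. We use the following results.

\begin{itemize}
\item[(K1)] For $\f\in\cH$ and $\e\ge0$, the composition of $\ff+\e\jj(\cdot,\f)$ with $\MA$ is the K-energy twisted by $\e\om_\f$, up to a constant. It is convex along psh geodesics, and its critical points are minimizers~\cite{BB}. If it is coercive, it has a critical point $\p$, which is a K\"ahler potential~\cite{CC}. Writing $\MA(\p)=e^u\mu_\rho$, the equation reads
\begin{equation}\label{equ:cscK}
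\tr_{\om_\p}(\theta+\e\om_\f+\ddc u)=n\frac{(K_X+\e L)\cdot L^{n-1}}{(L^n)}.
\end{equation}
\item[(K2)] For $p\ge1$, the Darvas metric~\cite{Dar} satisfies $d_p(\f,\p)^p=\int|\dot\f_0|^p\MA(\f)$, where $(\f_t)$ is the psh geodesic joining two K\"ahler potentials $\f,\p$. Up to constants depending only on $n$ and $p$, this is comparable to $\int|\f-\p|^p(\MA(\f)+\MA(\p))$. The energy $\en$ is affine along psh geodesics, and $d_1(\f,\p)=\en(\f)+\en(\p)-2\ten(\min\{\f,\p\})$ on $\cH$.
\item[(K3)] For $1<p\le2$, the midpoint of a psh geodesic satisfies~\cite{DL}
$$
d_p(0,\f_{1/2})^2\le\tfrac12d_p(0,\f_0)^2+\tfrac12d_p(0,\f_1)^2-\tfrac{p-1}4d_p(\f_0,\f_1)^2.
$$
\item[(K4)] Each potential of finite $p$-energy is a $d_p$-limit of K\"ahler potentials, with convergence of the entropy and the K-energy~\cite{BDL17}. In particular, $\inf\ff$ and $\sigma(X,L)$ can be computed on volume forms.
\end{itemize}

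We also use two standard facts of Bedford--Taylor theory. First, the Monge--Amp\`ere measure of the $\om$-psh envelope of a continuous function is carried by the contact set. Second, if $v\le v'$ are bounded and $\om$-psh, then $\MA(v)\le\MA(v')$ on $\{v=v'\}$.

\section{Berkovich spaces as limits of complex manifolds}\label{sec:limits}
In this section we compute the limits of Monge--Amp\`ere integrals and of exponential integrals attached to algebraic data.

\subsection{Universal fields}
We call a valued field \emph{small} if it has a countable dense subfield. Its residue field and value group are then countable. We call a non-Archimedean field \emph{universal} if it is algebraically closed and spherically complete, with value group $\R_{>0}$ and residue field of the cardinality of $\C$.

\begin{lem}\label{lem:univ} Two universal fields containing a common small valued field $k_0$, possibly trivially valued, are isometrically isomorphic over $k_0$. Every small extension of $k_0$ embeds in them over $k_0$.
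\end{lem}
\begin{proof} We may assume $k_0$ algebraically closed. In each of the two fields, adjoin to $k_0$ lifts of a transcendence basis of the residue field over that of $k_0$, as well as elements whose absolute values run through a fixed set representing a $\Q$-basis of $\R_{>0}/|k_0^\times|$. We obtain isomorphic Gauss extensions of $k_0$. The two universal fields are maximal immediate extensions of their algebraic closures, so they are isomorphic by Kaplansky's uniqueness theorem, which applies in residue characteristic $0$~\cite{Kap}.

The same construction, performed abstractly, embeds any small field in a universal one. This yields the second assertion.
\end{proof}

Fix an ultrafilter $\cU$ on $\N$. From now on, \textbf{limits in $j$ are taken along $\cU$, and assertions involving $j$ are meant for $\cU$-almost all $j$}. A \emph{scale} is a sequence of positive numbers $s=(s_j)$ with $\lim s_j=\infty$. The ultrapower $\C^\cU$ is an algebraically closed field, and
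$$
\cO:=\{c\in\C^\cU\mid|c|:=\lim|c_j|^{2/s_j}<\infty\}
$$
is a valuation ring of it. Elements of $\cO$ are called \emph{moderate}, and elements of its maximal ideal $\{|c|=0\}$ are called \emph{negligible}. The residue field, with the absolute value $|\cdot|$, is the \emph{Robinson field} of the scale. It is spherically complete (see~\cite{FG}), and hence universal.

Any subfield of $\cO$ is contained in a maximal one, $\Om$. The latter is algebraically closed, since $\cO$ is integrally closed in $\C^\cU$. It maps onto the Robinson field, since otherwise we could adjoin a lift of a transcendental element. We always identify the Robinson field with such a subfield $\Om\subset\cO$.

\subsection{Realizations}\label{sec:real}
Until the end of~\S\ref{sec:min}, we assume that $(X,L)$ is defined over $\Om$. Any finite collection of algebraic data over $\Om$ descends to a finitely generated $\Q$-algebra, whose inclusion in $\C^\cU$ is given by a sequence of homomorphisms to $\C$. By base change we obtain polarized complex manifolds $(X_j,L_j)$, along with realizations of sections, morphisms, and so on. The dimension and the intersection numbers are those of $(X,L)$.

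A Fubini--Study metric is realized by realizing its defining sections. We thus obtain $\om_j$, $\rho_j$ and $\theta_j$ satisfying~\eqref{equ:bounded}. Each PL function $f$ yields smooth functions $f_j$ on $X_j$, which are $\om_j$-psh when $f\in\cH$ is presented as a Fubini--Study metric minus $\chi$. We usually drop the index $j$ from $s_j$, $\mu_{\om_j}$, $\mu_{\rho_j}$ and the functionals on $X_j$.

A sequence of points $y_j\in X_j$ defines a point of $X(\C^\cU)=X(\cO)$, and hence by reduction a point $y\in X(\Om)$, which we call its limit. Each $y\in X(\Om)$ is the limit of its own realization. Since $\cO$ is local, a regular function $h$ near $y$ satisfies $\lim|h_j(y_j)|^{2/s}=|h(y)|$. Therefore $\lim f_j(y_j)/s=f(y)$ for any PL function $f$. As $X(\Om)$ is dense in $X^\an$, we get
\begin{equation}\label{equ:sup}
\lim s^{-1}\sup_{X_j}f_j=\sup_{X^\an}f.
\end{equation}
In particular, $f_j=O(s)$, and $f_j$ is independent of the presentation of $f$ up to $o(s)$, uniformly on $X_j$.

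The form $2a\om_j$ is induced by a projective embedding. Its top power is thus the sum of the squares of the Jacobians of the homogeneous coordinates, in the reference metric. These Jacobians are defined over $\Om$ and have no common zero, so~\eqref{equ:sup} gives
\begin{equation}\label{equ:volcomp}
\log(\mu_\om/\mu_\rho)=O(s).
\end{equation}

By~\eqref{equ:sup}, any sequence of positive measures $\mu_j$ on $X_j$ of bounded mass has a \emph{weak limit}. This is the Radon measure $\mu$ on $X^\an$ such that
$$
\int f\,\mu=\lim s^{-1}\int f_j\,\mu_j\quad\text{for all PL functions }f.
$$
Given functions $\p_j$ on $X_j$, we say that $\p_j/s$ \emph{converges uniformly} to $\p\in C^0(X^\an)$ if
$$
\lim s^{-1}\sup|\p_j-f_j|=\sup|\p-f|\quad\text{for all PL functions }f.
$$

\subsection{Monge--Amp\`ere integrals}
For one-parameter families, the next result goes back to~\cite{Fav}.

\begin{prop}\label{prop:MA} If $\chi_1,\dots,\chi_n$ are Fubini--Study metrics on line bundles over $X$, then $\bigwedge_i\ddc\chi_{i,j}$ converges weakly to $\bigwedge_i\ddc\chi_i$.
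\end{prop}
\begin{proof} By multilinearity, we may assume $\chi_i=\log\max_l|\tau_{il}|$, where $(\tau_{il})_l$ defines an embedding. It suffices to test against $f=\log\max_l|\tau_l|-\log\max_l|\tau'_l|$. Introduce indeterminates $\xi,\zeta,\zeta'$, let $Z_\xi$ be the zero-cycle cut out by the $n$ sections $\sum_l\xi_{il}\tau_{il}$, and set
$$
R:=\prod_{z\in Z_\xi}\frac{\sum_l\zeta_l\tau_l}{\sum_l\zeta'_l\tau'_l}(z)\in\Om(\xi,\zeta,\zeta')^\times.
$$
By Crofton's formula, $\int f_j\bigwedge_i\ddc\chi_{i,j}$ is the mean of $\log|R_j|^2$ for the standard Gaussian measure. For polynomials of bounded degree, this mean differs by $O(1)$ from the logarithm of the largest squared modulus of a coefficient. After division by $s$, it thus converges to $\log\|R\|$, where $\|\cdot\|$ is the Gauss norm.

On the other hand, $\log\|R\|=\sum_{z\in Z_\xi}f(z)$, where $\Om(\xi)$ carries the Gauss norm. Choose a model of $X$ with reduced special fiber on which the $\tau_{il}$ generate line bundles $\cM_i$. The reductions of the $\xi_{il}$ are algebraically independent over the residue field of $\Om$. The reductions of our $n$ sections therefore meet each component $Y$ of the special fiber in $(\cM_1\cdots\cM_n\cdot Y)$ points, all lying above its generic point. The image of $Z_\xi$ in $X^\an$ is thus $\sum_Y(\cM_1\cdots\cM_n\cdot Y)\delta_{x_Y}$, with $x_Y$ the Shilov point of $Y$. This is the definition of $\bigwedge_i\ddc\chi_i$.
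\end{proof}

\begin{cor}\label{cor:MA} For $\f,\f'\in\cH$ and $f$ a PL function, each of
$$
\en(\f),\quad\jj(\MA(\f),\f'),\quad\jj^\theta(\MA(\f)),\quad\ten(f)
$$
is the limit of $s^{-1}$ times the corresponding quantity on $X_j$.
\end{cor}
\begin{proof} The first three are linear combinations of integrals of PL functions against mixed Monge--Amp\`ere measures. For the last one, \eqref{equ:sup} yields $\lim\ten(f_j)/s\ge\ten(f)$. Conversely, pick $\f\le f$ as in (E4). By concavity of $\en$, we have $\ten(f_j)\le\en(\f_j)+\int(f_j-\f_j)\MA(\f_j)$, and hence $\lim\ten(f_j)/s\le\ten(f)+\e$.
\end{proof}

\subsection{A Laplace principle}
The following result identifies the Temkin metric with an asymptotic volume; compare~\cite{BJ17} over $\C((t))$.

\begin{thm}\label{thm:Laplace} Let $k\subset\Om$ be a non-Archimedean field of definition, and $f$ a PL function defined over $k$. Then
$$
\lim s^{-1}\log\int e^{f_j}\mu_\rho=\sup(f-\ld_k).
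$$
In particular, the right-hand side does not depend on $k$.
\end{thm}
\begin{proof} Pick $c>\sup(f-\ld_k)$. By~\eqref{equ:A} and compactness, there are finitely many tuples $g$ and a constant $C$ with the following property: at each point of $X^\an$, one of the tuples is defined and satisfies
$$
f<c+\log|\dlog g|_\rho\quad\text{and}\quad\max_i\big|\log|g_i|\big|<C.
$$
Apply this to the limit of an arbitrary sequence $y_j\in X_j$. It follows that each point of $X_j$ satisfies, for the realization of one of these tuples,
$$
e^{f_j}\mu_\rho\le e^{cs}|\dlog g|^2\quad\text{and}\quad\max_i\big|\log|g_i|^2\big|\le Cs.
$$
Since $g$ has bounded degree as a map to $(\C^\times)^n$, the integral of $|\dlog g|^2$ over the second region is $O(s^n)$. This proves the inequality $\le$.

For the converse, choose a dense Zariski open subset of $X$, defined over $k$, on which $K_X$ has a generator $\eta$, and on which $f$ and $\log|\eta|_\rho$ are rational combinations of functions $\log\max_l|u_l|$ with the $u_l$ invertible. Spread these data out over a $\Q$-variety whose function field lies in $k$.

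We now apply weak toroidalization~\cite[Theorem~1.1]{ADK}. It states that a dominant morphism of varieties in characteristic $0$ becomes a toroidal morphism of smooth varieties with snc boundaries after modifying the source and the target, in such a way that the complement of the boundary in the new source embeds in a prescribed dense open subset of the old one. We obtain a toroidal morphism $(\cX,D)\to(B,\Delta)$ of projective snc pairs over $\Q$, with $\Q(B)\subset k$, such that:
\begin{itemize}
\item the base change of $\cX\setminus D\to B$ to $k$ is a dense open subset $U\subset X$;
\item on $\cX\setminus D$, the $u_l$ are invertible and $\eta$ generates the relative canonical bundle.
\end{itemize}
The sheaf of relative logarithmic $1$-forms is locally free of rank $n$. We can thus cover $\cX$ by finitely many affine open sets $\cV$ on which its determinant is generated by some $\dlog g$, with the $g_i$ invertible on $\cV\setminus D$. Write $\eta=h_\cV\dlog g$, so that $h_\cV$ is invertible on $\cV\setminus D$.

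The absolute value is trivial on $\Q$, so each $x\in U^\an$ has a center on $\cX$. If it lies in $\cV$, set
$$
\ld_\cX(x):=\log|\eta|_\rho(x)-\log|h_\cV(x)|=\log|\dlog g|_\rho(x).
$$
This does not depend on $\cV$. The function $\ld_\cX$ is continuous on $U^\an$, since the points centered in a given $\cV$ form a closed set, and $\ld_\cX\le\ld_k$. By~\eqref{equ:Ainf} and the density of $U(\Om)$, it remains to show that the limit in the theorem is at least $f(y)-\ld_\cX(y)$ for each $y\in U(\Om)$.

The realization $y_j\in U_j\subset\cX(\C)$ converges to a point of $\cX(\C)$, lying in some $\cV$. Regular functions on $\cV$ are bounded along $y_j$, so $y$ is centered in $\cV$. Choose analytic coordinates $z$ at the limit point with $D=\{z_1\cdots z_r=0\}$. Let $W_j$ be the intersection of the fiber $U_j$ with the Euclidean ball about $y_j$, of a small fixed radius, in the coordinates $(\log z_1,\dots,\log z_r,z_{r+1},\dots)$.

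The set $W_j$ is an $n$-dimensional closed analytic subset of this ball, passing through its center. By Lelong's inequality, its Euclidean volume is bounded below independently of $j$. Its Euclidean volume form is $O(|\dlog g|^2)$, since $\dlog g$ generates the relative logarithmic $n$-forms. Finally, $h_\cV$ and the $u_l$ are Laurent monomials in $z_1,\dots,z_r$ up to units, so their moduli vary by bounded factors on $W_j$. As $\mu_\rho=|h_\cV|^2|\eta|_\rho^{-2}|\dlog g|^2$, we conclude that
$$
\log\int_{W_j}e^{f_j}\mu_\rho\ge\big(f_j+\log|h_\cV|^2-\log|\eta|^2_\rho\big)(y_j)-o(s)=s\big(f(y)-\ld_\cX(y)\big)-o(s).\qedhere
$$
\end{proof}

\section{Uniform estimates}\label{sec:estimates}
We now estimate arbitrary $\om_j$-psh functions on $X_j$, with losses of order $s$. Unless otherwise stated, the constants depend only on the data over $\Om$.

\subsection{Integrability and approximation}

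\begin{prop}\label{prop:Skoda} On $X_j$ we have $T=O(s)$. Furthermore, there exists $\beta\in(0,1]$ such that
$$
\int e^{-2\beta\p}\mu_\rho\le e^{O(s)}
$$
for all $\om_j$-psh functions $\p$ with $\sup\p=0$.
\end{prop}

\begin{prop}\label{prop:approx} Let $\p_j$ be continuous $\om_j$-psh functions with $\sup|\p_j|=O(s)$. There is a constant $C$, depending on the sequence, such that for each large $m$ we can find $\f^m\in\cH$ with
$$
m(\p_j-\f^m_j)\le Cs\quad\text{and}\quad\int e^{m(\f^m_j-\p_j)}\mu_\rho\le e^{Cs}.
$$
\end{prop}

The first lemma is a uniform version of Demailly's approximation~\cite{Dem92}. Pointwise norms are taken in the reference metrics, and we set $m_0:=(2n+3)a$.

\begin{lem}\label{lem:Bergman} There exists $C_0$ with the following property. For $m>m_0$ and $\p$ continuous and $\om_j$-psh, there are $\tau_1,\dots,\tau_r\in H^0(X_j,mL_j)$, with $r$ depending only on $m$, such that $\cB:=\sum_l|\tau_l|^2$ satisfies
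$$
\cB\ge e^{(m-m_0)\p-C_0s}\quad\text{and}\quad\int\cB\,e^{-(m-m_0)\p}\mu_\rho\le r.
$$
\end{lem}
\begin{proof} Set $p:=m-m_0$, and let $H:=2aL_j$ be the hyperplane bundle of the embedding that induces $2a\om_j$. Equip the space of sections of $K_{X_j}+(n+1)H+pL_j$ with the norm $\|u\|^2=\int|u|^2e^{-p\p}$, where $|u|^2$ is viewed as a volume form.

Given $x\in X_j$, choose $n$ general linear forms of norm $1$ vanishing at $x$, whose differentials are almost orthonormal on $T_xX_j$. They cut out a flag of smooth subvarieties, ending with a finite set that contains $x$. Starting from a section on this finite set supported at $x$, apply $n$ times the Ohsawa--Takegoshi theorem for adjoint bundles, whose constant is universal~\cite{Dem00}. Its curvature assumptions hold thanks to the extra copy of $H$. We obtain $u$ with $\|u\|=1$ and $|u|^2\ge C^{-1}e^{p\p}\mu_\om$ at $x$, where $C$ depends only on $n$ and $(H^n)$.

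An orthonormal basis $(u_i)$ therefore satisfies $\sum_i|u_i|^2\ge C^{-1}e^{p\p}\mu_\om$ everywhere. Let the $\tau_l$ be the products of the $u_i$ with the sections of $aL_j-K_{X_j}$ that define $\chi_-=a\chi-\rho$. Then $\cB\mu_\rho=\sum_i|u_i|^2$, and we conclude by~\eqref{equ:volcomp}.
\end{proof}

As in~\cite{DGG}, we use finite projections. Let $\pi\colon X\to\PP^n$ be a finite morphism, of degree $d$, given by sections of $2aL$, and let $\f^\pi\in\cH$ be the function they define. Then $\MA(\f_j^\pi)=d^{-1}\pi_j^*\om_\FS^n$, and integration by parts gives
\begin{equation}\label{equ:CLN}
\Big|\int\p\,\big(\MA(\f^\pi_j)-\mu_\om\big)\Big|\le2n\sup|\f_j^\pi|=O(s)
\end{equation}
for all $\om_j$-psh functions $\p$.

\begin{lem}\label{lem:sections} Fix $m$ and a basis of $H^0(X,mL)$. For a nonzero $\tau\in H^0(X_j,mL_j)$, let $\|\tau\|$ be the largest modulus of its coordinates in the realized basis. Then both $\sup\log|\tau|^2$ and $\int\log|\tau|^2\mu_\om$ are equal to $\log\|\tau\|^2+O(s)$, with a constant depending on $m$.
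\end{lem}
\begin{proof} The upper bound follows from~\eqref{equ:sup}. For the lower bound, choose $\tau_j$ with $\|\tau_j\|=1$ minimizing the integral. Its coordinates are moderate, and reduce to those of a nonzero section $\tau$ over $\Om$. Since $X$ is integral, the norm of $\tau^{2a}$ under $\pi$ is a nonzero homogeneous polynomial. The norm is a polynomial map, so the norm $P_j$ of $\tau_j^{2a}$ has a coefficient of modulus at least $e^{-O(s)}$. Thus $\int_{\PP^n}\log|P_j|^2\om_\FS^n\ge-O(s)$. This means that $\int\log|\tau_j|^2\MA(\f^\pi_j)\ge-O(s)$, and we conclude by~\eqref{equ:CLN}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:Skoda}] By regularization we may assume $\p$ smooth, with $\sup\p=0$. Apply Lemma~\ref{lem:Bergman} with $m=m_0+1$. Then $\sup\log\cB\ge-C_0s$, and hence $\int\log\cB\,\mu_\om\ge-O(s)$ by Lemma~\ref{lem:sections}. Jensen's inequality and~\eqref{equ:volcomp} give $\int(\log\cB-\p)\mu_\om\le O(s)$. Thus $T=O(s)$.

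For $C$ large, $v:=2a(\p-\f_j^\pi)-Cs$ is nonpositive and $\pi_j^*\om_\FS$-psh. Its sum $v'$ over the fibers of $\pi_j$ is $d\om_\FS$-psh on $\PP^n$. It satisfies $v\ge v'\circ\pi_j$, and its mean is at least $-O(s)$, by~\eqref{equ:CLN} and the bound on $T$. The uniform Skoda estimate on $\PP^n$ yields $c>0$ with
$$
\int e^{-cv}\pi_j^*\om_\FS^n\le d\int e^{-cv'}\om_\FS^n\le e^{O(s)}.
$$
Now choose finitely many projections whose ramification loci have empty intersection. As for~\eqref{equ:volcomp}, we have $\mu_\rho\le e^{O(s)}\sum_\pi\pi_j^*\om_\FS^n$, and the result follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:approx}] Apply Lemma~\ref{lem:Bergman} to $\p_j$. Since $m_0\p_j=O(s)$ and $\log r\le s$, the two inequalities hold for $\frac1m\log\cB$ in place of $\f_j^m$, with $C$ independent of $m$.

Now fix $m$. The sections $\tau_l$ satisfy $\int|\tau_l|^2\mu_\om\le e^{O(s)}$. By Jensen's inequality and Lemma~\ref{lem:sections}, their coordinates are moderate. After a negligible perturbation, they thus realize sections defined over $\Om$. As $\cB\ge e^{-O(s)}$, this perturbation changes $\log\cB$ by $o(1)$, and the sections over $\Om$ have no common zero. They define $\f^m$.
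\end{proof}

\subsection{A priori estimates}\label{sec:apriori}
For a volume form $\mu$ on $X_j$ and $q\ge1$, set
$$
S_q(\mu):=\sup\big\{\|v\|_{L^q(\mu)}\mid v\text{ is }\om_j\text{-psh},\ \sup v=0\big\}.
$$
By~\eqref{equ:Gibbs} and Proposition~\ref{prop:Skoda}, we have
\begin{equation}\label{equ:S1}
0\le\jj(\mu)\le S_1(\mu)\le(2\beta)^{-1}\Ent(\mu)+O(s).
\end{equation}
We will also use the elementary implication, valid for $R\ge1$,
\begin{equation}\label{equ:moment}
\int e^h\mu\le e^R\ \Longrightarrow\ \|h_+\|_{L^q(\mu)}\le C_qR.
\end{equation}
The next lemma follows the envelope method of~\cite{GL}.

\begin{lem}\label{lem:env} Let $\p$ be a K\"ahler potential, $\mu=\MA(\p)$, and $\f\in\cH$. If $\kappa:=\mu\{\p<\f\}<1$, then
\begin{gather}
\|(\f-\p)_+\|_{L^q(\mu)}\le(S_q(\mu)+\osc\f)\,\kappa^{1/n},\label{equ:env1}\\
\sup(\f-\p)\lesssim(S_{n+1}(\mu)+\osc\f)\,\kappa^{1/(n(n+1))}.\label{equ:env2}
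\end{gather}
In particular, if $\sup\p=0$, then
\begin{equation}\label{equ:env3}
\sup|\p|\lesssim S_{n+1}(\mu)\quad\text{and}\quad\int(-R-\p)_+\,\mu\le S_1(\mu)^{1+1/n}R^{-1/n}\ \text{ for }R>S_1(\mu).
\end{equation}
\end{lem}
\begin{proof} Pick $b\ge1$ with $b^n\kappa<1$, and let $v$ be the psh envelope of $h:=\f-b(\f-\p)_+$. The $\om_j$-psh function $b^{-1}v+(1-b^{-1})\f$ lies below $\p$, with equality on $\{v=h\}\cap\{\p<\f\}$. On this set we thus have $\MA(v)\le b^n\mu$. Since $b^n\kappa<1$, the contact set $\{v=h\}$ must meet $\{\p\ge\f\}$, and hence $\sup v\ge\inf\f$. Therefore
$$
b(\f-\p)_+\le\f-v\le\osc\f+(\sup v-v),
$$
which gives~\eqref{equ:env1} as $b\to\kappa^{-1/n}$.

Next set $q:=n+1$, $S:=S_q(\mu)+\osc\f$ and $\kappa(t):=\mu\{\p<\f-t\}$. Applying~\eqref{equ:env1} to $\f-t$ gives $r^q\kappa(t+r)\le S^q\kappa(t)^{1+1/n}$ for $t,r\ge0$. Thus $\kappa(t)$ is at least halved when $t$ increases by $2S\kappa(t)^{1/(nq)}$. Summing these increments proves~\eqref{equ:env2}, as $\mu$ has full support. For~\eqref{equ:env3}, take $\f=-R$ and note that $\kappa\le S_1(\mu)/R$; the first estimate follows with $R=2S_{n+1}(\mu)$.
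\end{proof}

We now adapt the $C^0$ estimate of~\cite{CC}, keeping track of its dependence on $s$.

\begin{prop}\label{prop:CC} For each $C_1$ there exists $C_2$ with the following property. Let $\p$ solve~\eqref{equ:cscK} on $X_j$, with $0\le\e\le1$ and $\e\sup|\f|\le s$. If $\mu=\MA(\p)$ satisfies $\Ent(\mu)\le C_1s$, then $\mu\le e^{C_2s}\mu_\rho$.
\end{prop}
\begin{proof} The constants below may depend on $C_1$. Normalize $\p$ by $\sup\p=0$, write $\mu=e^u\mu_\rho$, and set $R:=s+\sup|\p|$. Since $\int e^{-u}\mu\le e^{O(s)}$, the negative part of $u$ is $O(s)$ in $L^2(\mu)$, by~\eqref{equ:moment}. Hence $I:=\int(u^2+s^2)^{1/2}\mu$ satisfies $s\le I\le O(s)$. Set $w:=(u^2+s^2)^{1/2}/I$, and let $v$ be the K\"ahler potential with $\MA(v)=w\mu$ and $\sup v=0$. Consider
$$
Q:=u+\e\f+\beta v-(a+2)\p.
$$
Traces and Laplacians are taken with respect to $\om_\p$. By~\eqref{equ:cscK}, \eqref{equ:bounded} and the arithmetic-geometric mean inequality,
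$$
\Delta Q\ge-C-(a+1)\tr\om+\beta(nw^{1/n}-\tr\om)-(a+2)(n-\tr\om)\ge\beta nw^{1/n}-C'.
$$
At a maximum point of $Q$ we thus have $w=O(1)$, and hence $u=O(s)$. It follows that
\begin{equation}\label{equ:ubound}
u\le O(R)-\beta v\quad\text{on }X_j.
\end{equation}
By Cauchy--Schwarz and Proposition~\ref{prop:Skoda}, any $\om_j$-psh function $v'$ with $\sup v'=0$ then satisfies $\int e^{-\beta v'}\mu\le e^{O(R)}$. Thus $S_{2n+2}(\mu)=O(R)$ by~\eqref{equ:moment}, while $S_1(\mu)=O(s)$ by~\eqref{equ:S1}. H\"older's inequality and~\eqref{equ:env3} give $c\in(0,1)$ such that
$$
\sup|\p|\lesssim S_{n+1}(\mu)\le S_1(\mu)^cS_{2n+2}(\mu)^{1-c}=O(s^cR^{1-c}).
$$
Hence $R=O(s)$. Now~\eqref{equ:ubound} shows that $\|u\|_{L^2(\mu)}=O(s)$, so that $\|w\|_{L^2(\mu)}=O(1)$. Using Cauchy--Schwarz and~\eqref{equ:env3} once more, we get
$$
\sup|v|\lesssim S_{n+1}(w\mu)=O(S_{2n+2}(\mu))=O(s).
$$
We conclude by~\eqref{equ:ubound}.
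\end{proof}

\section{Convergence of the free energy}\label{sec:conv}
This section compares the free energy of $X^\an$ with that of the $X_j$. No stability assumption is made here.

\subsection{Compactness}

\begin{defi} A sequence of volume forms $\mu_j$ on $X_j$ is \emph{bounded} if $\Ent(\mu_j)=O(s)$.
\end{defi}

\begin{thm}\label{thm:compact} Let $(\mu_j)$ be a bounded sequence, with weak limit $\mu$. Then $\mu\in\cM^1$, and:
\begin{itemize}
\item[(i)] $\Ent(\mu)\le\lim\Ent(\mu_j)/s$;
\item[(ii)] $\jj(\mu)=\lim\jj(\mu_j)/s$, and hence $\jj(\mu,\f)=\lim\jj(\mu_j,\f_j)/s$ for all $\f\in\cH$;
\item[(iii)] $\jj^\theta(\mu)=\lim\jj^\theta(\mu_j)/s$.
\end{itemize}
\end{thm}
\begin{proof} If $f\le\ld$ is PL, then~\eqref{equ:Gibbs} and Theorem~\ref{thm:Laplace} give $\int f\mu\le\lim\Ent(\mu_j)/s$. This proves (i).

For $\f\in\cH$ we have $\jj(\mu_j)\ge\en(\f_j)-\int\f_j\mu_j$. Thus $\jj(\mu)\le\lim\jj(\mu_j)/s$, which is finite by~\eqref{equ:S1}. For the converse, write $\mu_j=\MA(\p_j)$ with $\sup\p_j=0$, and pick $\e>0$. By~\eqref{equ:env3}, there is a constant $R$ such that $\p'_j:=\max\{\p_j,-Rs\}$ satisfies $\int(\p'_j-\p_j)\mu_j\le\e s$. Apply Proposition~\ref{prop:approx} to $\p_j'$. By monotonicity of $\en$ and~\eqref{equ:Gibbs},
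$$
\en(\p_j)\le\en(\f_j^m)+\frac{Cs}m,\qquad\int(\f_j^m-\p'_j)\,\mu_j\le\frac{\Ent(\mu_j)+Cs}m.
$$
Since $\jj(\mu_j)=\en(\p_j)-\int\p_j\mu_j$, we obtain
$$
\lim\jj(\mu_j)/s\le\en(\f^m)-\int\f^m\mu+\e+O(1/m)\le\jj(\mu)+\e+O(1/m).
$$
This proves (ii).

Finally, pick $\f\in\cH$ with $\jj(\mu,\f)\le\e\le1$. By (ii), (E1), (E2) and the bound $T=O(s)$, we have
$$
|\jj^\theta(\mu_j)-\jj^\theta(\MA(\f_j))|\le C\e^\alpha s,\qquad|\jj^\theta(\mu)-\jj^\theta(\MA(\f))|\le C\e^\alpha,
$$
with $C$ independent of $\f$. Thus (iii) follows from Corollary~\ref{cor:MA}.
\end{proof}

A pointwise bound on the density gives convergence of the potentials.

\begin{prop}\label{prop:unif} Let $\mu_j=\MA(\p_j)$ be volume forms with $\sup\p_j=0$ and $\mu_j\le e^{C_2s}\mu_\rho$, and let $\mu$ be their weak limit. Then $\ld\le C_2$ on the support of $\mu$, and $\p_j/s$ converges uniformly to a function $\p\in\CPSH$ with $\MA(\p)=\mu$.
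\end{prop}
\begin{proof} If $f\le\ld$ is PL, then Jensen's inequality and Theorem~\ref{thm:Laplace} give
$$
\int\max\{f_j,C_2s\}\,\mu_j\le\log\Big(e^{C_2s}+\int e^{f_j}\mu_j\Big)\le C_2s+o(s).
$$
Thus $f\le C_2$ on the support of $\mu$, which proves the first point.

By Proposition~\ref{prop:Skoda} and~\eqref{equ:moment} we have $S_{n+1}(\mu_j)=O(s)$, and hence $\p_j=O(s)$ by~\eqref{equ:env3}. Let $\f^m$ and $C$ be given by Proposition~\ref{prop:approx}, and set $C_3:=|C|+|C_2|+1$. Chebyshev's inequality yields
$$
\mu_j\{\p_j<\f_j^m-C_3s/m\}\le e^{-s}.
$$
By~\eqref{equ:env2}, we infer $\f^m_j-\p_j\le C_3s/m+o(s)$. Therefore $\lim s^{-1}\sup|\p_j-\f_j^m|\le C_3/m$. By~\eqref{equ:sup}, the sequence $(\f^m)$ is uniformly Cauchy, and $\p_j/s$ converges uniformly to its limit $\p$. Finally, Theorem~\ref{thm:compact} gives $\jj(\mu,\f^m)\le2C_3/m$, and hence $\MA(\p)=\lim_m\MA(\f^m)=\mu$.
\end{proof}

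\subsection{Recovery sequences}

\begin{thm}\label{thm:recovery} Each $\mu\in\cM^1$ of finite entropy is the weak limit of a bounded sequence $(\mu_j)$ with $\lim\Ent(\mu_j)/s=\Ent(\mu)$, and hence $\lim\ff(\mu_j)/s=\ff(\mu)$.
\end{thm}

We call $(\mu_j)$ a \emph{recovery sequence} for $\mu$.

\begin{lem}\label{lem:diag} Let $(\f^i)$ be a maximizing sequence for $\mu\in\cM^1$. For each $i$, let $(\mu_j^i)_j$ be volume forms with $\Ent(\mu_j^i)\le c_is$, where $(c_i)$ is bounded. Assume that $\e_i:=\lim_j\jj(\mu_j^i,\f_j^i)/s$ tends to $0$. Then there are indices $i(j)\to\infty$ such that $\mu_j:=\mu_j^{i(j)}$ converges weakly to $\mu$ and satisfies $\Ent(\mu_j)\le c_{i(j)}s$. If sets $U_i\in\cU$ are given, we can also require $j\in U_{i(j)}$.
\end{lem}
\begin{proof} Set $\e'_l:=1/l+\sup_{i\ge l}(\e_i+\jj(\mu,\f^i))$. By (E1) and Corollary~\ref{cor:MA}, we may shrink $U_i$ so that each $j\in U_i$ satisfies $\Ent(\mu^i_j)\le c_is$ and $\jj(\mu_j^i,\f_j^l)\lesssim\e'_ls$ for all $l\le i$. Let $i(j)$ be the largest $i\le j$ with $j\in U_i$. Then $i(j)\to\infty$, and $(\mu_j)$ is bounded. By Theorem~\ref{thm:compact}, its weak limit $\mu'$ satisfies $\jj(\mu',\f^l)\lesssim\e'_l$ for all $l$. Hence $\mu'=\lim_l\MA(\f^l)=\mu$.
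\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:recovery}] Pick $\f\in\cH$ and an integer $b\ge1$. By the Aubin--Yau theorem, there is a K\"ahler potential $\p_j$ such that
$$
\mu_j:=\MA(\p_j)=e^{b(\p_j-\f_j)}\mu_\rho.
$$
The maximum principle and~\eqref{equ:volcomp} give $\p_j=O(s)$, and the equation yields
$$
\Ent(\mu_j)+b\,\jj(\mu_j,\f_j)=b\big(\en(\p_j)-\en(\f_j)\big).
$$
Apply Proposition~\ref{prop:approx} to $\p_j$, and define $b'$ by $1/b'=1/b+1/m$. Since $\int e^{b(\p_j-\f_j)}\mu_\rho=1$, H\"older's inequality gives
$$
\frac1{b'}\log\int e^{b'(\f^m_j-\f_j)}\mu_\rho\le\frac{Cs}m.
$$
By Theorem~\ref{thm:Laplace}, this implies $\f^m\le\f+\ld/b'+C/m$. Therefore
$$
\lim\frac{\en(\p_j)}s\le\en(\f^m)+\frac Cm\le\jj(\mu)+\int\f^m\mu+\frac Cm\le\jj(\mu)+\int\f\,\mu+\frac{\Ent(\mu)}{b'}+\frac{2C}m.
$$
Letting $m\to\infty$, we obtain
$$
\lim s^{-1}\big(\Ent(\mu_j)+b\,\jj(\mu_j,\f_j)\big)\le\Ent(\mu)+b\,\jj(\mu,\f).
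$$
Now take $b=i$ and $\f=\f^i$ with $\jj(\mu,\f^i)\le i^{-2}$. Since $\Ent\ge-O(s)$ by~\eqref{equ:S1}, the resulting sequences satisfy the assumptions of Lemma~\ref{lem:diag}, with $c_i=\Ent(\mu)+2/i$. We conclude by that lemma and Theorem~\ref{thm:compact}.
\end{proof}

\subsection{Transfer of coercivity}

\begin{thm}\label{thm:transfer} Let $(X_\C,L_\C)$ be any complex form of the $\Om$-variety $(X,L)$. Then:
\begin{itemize}
\item[(i)] for each $\sigma<\sigma(X_\C,L_\C)$ we have $\ff\ge\sigma\jj-O(s)$ on $X_j$;
\item[(ii)] $\sigma(X,L)=\sigma(X_\C,L_\C)$.
\end{itemize}
\end{thm}
\begin{proof} The complex form is given by a countable field $k_0\subset\Om$ and an embedding $k_0\to\C$. After enlarging $k_0$ and extending the embedding, we may assume that $k_0$ is a field of definition. Equip $k_0$ with the \emph{trivial} absolute value, and let $Y$ be the base change of the $k_0$-model of $X$ to a universal extension. By Lemma~\ref{lem:univ}, the space $Y^\an$ and its functionals are well defined up to isomorphism. We have two kinds of realizations of $Y$:
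\begin{itemize}
\item[(a)] the constant sequence $X_\C$, at any scale;
\item[(b)] the sequence $X_j$, at any scale $s'$ with $s'/s\to\infty$.
\end{itemize}
Indeed, in both cases $k_0$ is a trivially valued subfield of the ring of moderate sequences, and we choose the Robinson field so that it contains $k_0$.

Suppose that (i) fails. By (K4), there are volume forms $\mu_j$ on $X_j$ with $(\sigma\jj-\ff)(\mu_j)/s\to\infty$. Recall that $\Ent\ge-O(s)$ and $|\jj^\theta|=O(\jj+s)$. Thus $s'_j:=\jj(\mu_j)$ satisfies $s'/s\to\infty$, and $\Ent(\mu_j)=O(s')$. Theorem~\ref{thm:compact}, applied to (b), yields a measure $\mu$ on $Y^\an$ with $\jj(\mu)=1$ and $\ff(\mu)\le\sigma$. Theorem~\ref{thm:recovery}, applied to (a), then yields volume forms $\nu_j$ on $X_\C$ with $\jj(\nu_j)\to\infty$ and $\lim\ff(\nu_j)/\jj(\nu_j)\le\sigma$. This contradicts the choice of $\sigma$, and proves (i). Using recovery sequences, we also get the inequality $\ge$ in (ii).

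Now pick $\sigma>\sigma(X_\C,L_\C)$, and $c>0$ with $\sigma-2c>\sigma(X_\C,L_\C)$. There are volume forms on $X_\C$ along which $\ff-(\sigma-2c)\jj\to-\infty$. Their energies form a scale, for which they are bounded. By (a), we obtain $\mu$ on $Y^\an$ with $\jj(\mu)=1$ and $\ff(\mu)\le\sigma-2c$. Fix $C>\Ent(\mu)$. By (b), for any scale $s'$ with $s'/s\to\infty$, there are volume forms $\mu_j$ on $X_j$ such that
\begin{equation}\label{equ:destab}
(\ff-\sigma\jj)(\mu_j)\le-cs'_j\quad\text{and}\quad\Ent(\mu_j)\le Cs'_j.
\end{equation}

We claim that the same holds with $s'=Rs$, for arbitrarily large integers $R$. Let $U_R$ be the set of $j$ for which~\eqref{equ:destab} has no solution with $s_j'=Rs_j$. If $U_R\in\cU$ for all large $R$, let $R(j)$ be the largest $R\le j$ with $j\in U_R$. Then $R(j)\to\infty$, and the scale $s'_j=R(j)s_j$ gives a contradiction. This proves the claim. By Theorem~\ref{thm:compact}, we get measures on $X^\an$ with $\ff-\sigma\jj\le-cR$ for arbitrarily large $R$. Hence $\sigma(X,L)\le\sigma$.
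\end{proof}

\section{Minimizers over a Robinson field}\label{sec:min}
In this section, \textbf{we assume that $(X,L)$ is stable}. We denote by $\cS\subset\cM^1$ the set of minimizers of $\ff$ over $\Om$. By Theorem~\ref{thm:transfer} and (E2), any volume form $\mu_j$ on $X_j$ satisfies
\begin{equation}\label{equ:Fbound}
\ff(\mu_j)\le Cs\ \Longrightarrow\ \Ent(\mu_j)\le C's,
\end{equation}
where $C'$ depends only on $C$.

\subsection{Existence and regularity}

\begin{thm}\label{thm:min} The set $\cS$ is nonempty, and $\min\ff=\lim s^{-1}\inf_{X_j}\ff$. Each $\mu\in\cS$ is the Monge--Amp\`ere measure of a function in $\CPSH$, and $\ld$ is bounded on its support.
\end{thm}
\begin{proof} Choose volume forms with $\ff(\mu_j)\le\inf_{X_j}\ff+1$. Since $\ff(\mu_\om)=O(s)$, the sequence is bounded, by~\eqref{equ:Fbound}. By Theorems~\ref{thm:compact} and~\ref{thm:recovery}, its weak limit $\mu$ satisfies
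$$
\ff(\mu)\le\lim s^{-1}\inf_{X_j}\ff\le\ff(\nu)
$$
for all $\nu\in\cM^1$. This proves the first assertion.

Now let $\mu\in\cS$ be arbitrary. For each $i$, pick $\f^i\in\cH$ with $\jj(\mu,\f^i)\le1/i$, and $\e_i\in(0,1]$ with $\e_i\sup|\f^i|<1$. The functional $\ff+\e_i\jj(\cdot,\f_j^i)$ is coercive on $X_j$. By (K1), it is minimized by a volume form $\mu_j^i$ whose potential solves~\eqref{equ:cscK}. Comparing with a recovery sequence for $\mu$, we get
$$
\lim_js^{-1}\big(\ff(\mu_j^i)+\e_i\jj(\mu_j^i,\f_j^i)\big)\le\min\ff+\e_i/i.
$$
Since $\lim_j\ff(\mu_j^i)/s\ge\min\ff$, this implies $\lim_j\jj(\mu_j^i,\f_j^i)/s\le1/i$. By~\eqref{equ:Fbound} and Proposition~\ref{prop:CC}, it also implies $\Ent(\mu_j^i)\le C_1s$ and $\mu_j^i\le e^{C_2s}\mu_\rho$, with constants independent of $i$. By Lemma~\ref{lem:diag}, $\mu$ is thus the weak limit of volume forms $\mu_j\le e^{C_2s}\mu_\rho$, and Proposition~\ref{prop:unif} applies.
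\end{proof}

\subsection{An invariant minimizer}
Let $k\subset\Om$ be a field of definition, and $G:=\Aut(\Om/k)$ the group of isometric automorphisms of $\Om$ over $k$. It acts on $X^\an$, preserving $\cH$ and all the functionals of~\S\ref{sec:prelim}. It does not act on the $X_j$, so the limit of the cscK metrics has no obvious reason to be invariant.

\begin{thm}\label{thm:inv} The set $\cS$ contains a $G$-invariant measure.
\end{thm}

Fix $1<p<q<1+1/n$, and write $\f^\circ:=\f-\en(\f)$.

\begin{lem}\label{lem:N} Let $\mu_j=\MA(\p_j)$ be a bounded sequence, with weak limit $\mu$. Then
$$
N(\mu):=\lim s^{-1}d_p(0,\p_j^\circ)
$$
is finite and depends only on $\mu$. Moreover, $N(g\mu)=N(\mu)$ for all $g\in G$.
\end{lem}
\begin{proof} Normalize $\p_j$ by $\sup\p_j=0$. By~\eqref{equ:S1} we have $S_1(\mu_j)=O(s)$, and hence $\en(\p_j)=O(s)$. The identity
$$
\int|\p_j|^q\mu_j=q(q-1)\int_0^\infty R^{q-2}\Big(\int(-R-\p_j)_+\,\mu_j\Big)dR
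$$
and~\eqref{equ:env3} show that $\p_j=O(s)$ in $L^q(\mu_j)$. The same holds in $L^q(\mu_\om)$, by Proposition~\ref{prop:Skoda} and~\eqref{equ:moment}. By (K2), we get $d_q(0,\p_j^\circ)=O(s)$.

Let $\lambda_j$ be the law, under $\mu_\om$, of $s^{-1}$ times the initial speed of the geodesic from $0$ to $\p_j^\circ$. These probability measures on $\R$ have bounded moments of order $q$. They thus converge to a probability measure $\lambda$, with
$$
N(\mu)^p=\int|x|^p\lambda(dx)\quad\text{and}\quad\lim s^{-1}d_1(cs,\p_j^\circ)=\int|x-c|\,\lambda(dx)\quad(c\in\R).
$$
The integrals on the right determine $\lambda$. It is therefore enough to prove that
\begin{equation}\label{equ:intrinsic}
\int|x-c|\,\lambda(dx)=\lim_{i\to\infty}\Big(c-2\ten\big(\min\{(\f^i)^\circ,c\}\big)\Big)
\end{equation}
for any maximizing sequence $(\f^i)$ for $\mu$, since the right-hand side is defined on $X^\an$ alone and is $G$-equivariant.

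Pick $\f\in\cH$ with $\jj(\mu,\f)<\e\le1$, so that $\jj(\mu_j,\f_j)\le\e s$. By (K2) and Corollary~\ref{cor:MA}, $s^{-1}d_1(cs,\f_j^\circ)$ converges to $c-2\ten(\min\{\f^\circ,c\})$. Thus~\eqref{equ:intrinsic} will follow from the estimate
\begin{equation}\label{equ:d1}
d_1(\f_j^\circ,\p_j^\circ)\le C\e^\alpha s,
\end{equation}
with $C$ independent of $\f$.

Set $h:=\f_j^\circ-\p_j^\circ$, and let $v$ be the psh envelope of $\min\{\f_j^\circ,\p_j^\circ\}$. On $\{v<\f_j^\circ\}$, the measure $\MA(v)$ is carried by $\{v=\p_j^\circ\}$ and is dominated by $\mu_j$. By concavity of $\en$, we get
$$
d_1(\f_j^\circ,\p_j^\circ)=2\big(\en(\f_j^\circ)-\en(v)\big)\le2\int(\f_j^\circ-v)\MA(v)\le2\int|h|\,\mu_j.
$$
The mean $\bar h:=\int h\,\mu_j$ equals $\jj(\mu_j,\f_j)\in[0,\e s]$. Let $w$ be the sign of $h-\bar h$, and consider the probability measure $\nu:=\big(1+\frac12(w-\int w\,\mu_j)\big)\mu_j$. Since $\nu\le2\mu_j$, we have $\jj(\nu)\le2S_1(\mu_j)=O(s)$. By (E3),
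$$
\int|h-\bar h|\,\mu_j=2\int h\,(\nu-\mu_j)\le C\e^\alpha s.
$$
This proves~\eqref{equ:d1}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:inv}] Pick $\mu^0,\mu^1\in\cS$, with recovery sequences $\mu^0_j=\MA(\p_j^0)$ and $\mu^1_j=\MA(\p_j^1)$, where both potentials have energy $0$. By (K2), we have
$$
\delta(\mu_j^0,\mu_j^1)\le\int(\p_j^0-\p_j^1)(\mu_j^1-\mu_j^0)\lesssim d_1(\p_j^0,\p_j^1)\le d_p(\p_j^0,\p_j^1).
$$
For $\f\in\cH$, (E1) gives $\jj(\mu_j^0,\f_j)\lesssim\delta(\mu_j^0,\mu_j^1)+\jj(\mu_j^1,\f_j)$. We pass to the limit, and let $\f$ run through a maximizing sequence for $\mu^1$. This yields
$$
\delta(\mu^0,\mu^1)\lesssim\lim s^{-1}d_p(\p_j^0,\p_j^1).
$$

By (K1), the free energy of the geodesic midpoint of $\p_j^0$ and $\p_j^1$ is at most $s\min\ff+o(s)$. By (K4), we can replace this midpoint with a K\"ahler potential of energy $0$, at the cost of errors at most $1$ in $d_p$ and in the free energy. By~\eqref{equ:Fbound} and Theorem~\ref{thm:compact}, the corresponding volume forms are bounded, and their weak limit $\mu'$ lies in $\cS$. Now (K3) gives
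$$
N(\mu')^2\le\tfrac12N(\mu^0)^2+\tfrac12N(\mu^1)^2-c\,\delta(\mu^0,\mu^1)^2,
$$
where $c>0$ depends only on $n$ and $p$.

It follows that every sequence in $\cS$ along which $N$ tends to $\inf_\cS N$ is Cauchy. By (E1), all such sequences converge to one and the same measure, which lies in $\cS$ since $\ff$ is lsc. The group $G$ permutes these sequences, and hence fixes their limit.
\end{proof}

\section{Descent and conclusion}\label{sec:descent}
We now return to arbitrary non-Archimedean fields, and indicate the ground field by a subscript.

\subsection{Averaging over automorphisms}
The next lemma replaces integration over $G$. Its proof uses independent conjugates, a familiar device in the model theory of valued fields~\cite{HHM}.

\begin{lem}\label{lem:average} Let $k\subset\Om$ be a small non-Archimedean field of definition, and $G=\Aut(\Om/k)$. For any $\f\in\cH_\Om$ and $\e>0$, some finite average of $G$-translates of $\f$ is uniformly within $\e$ of a function in $\cH_k$.
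\end{lem}
\begin{proof} Let $k^a\subset\Om$ be the completed algebraic closure of $k$. Write $\chi+\f=\frac1m\log\max_\nu|\tau_\nu|$. The coordinates of the $\tau_\nu$ in a basis defined over $k$ span a $k^a$-subspace of $\Om$ of finite dimension $d$. Given $\kappa\in(0,1)$, choose a basis $c_1,\dots,c_d$ of this subspace such that
$$
\kappa\max_l|\lambda_l|\le\Big|\sum_l\lambda_lc_l\Big|\le\max_l|\lambda_l|\quad\text{for all }\lambda_l\in k^a.
$$
Write $\tau_\nu=\sum_lc_l\tau_{\nu l}$ with $\tau_{\nu l}$ defined over $k^a$. Then $\f':=\frac1m\log\max_{\nu,l}|\tau_{\nu l}|-\chi$ lies in $\cH_{k^a}$, and $\f\le\f'$.

Let $k_1$ be the closure of $k^a(c_1,\dots,c_d)$, and pick $r\ge d$. Since $k^a$ is algebraically closed, the tensor norm on the $r$-fold tensor power of $k_1$ over $k^a$ is multiplicative~\cite{Poi}. Its fraction field is small, and hence embeds in $\Om$ over $k^a$. By Lemma~\ref{lem:univ}, the resulting $r$ embeddings of $k_1$ extend to elements $g_1,\dots,g_r\in G$.

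By definition of the tensor norm, the matrix $(g_ic_l)_{i,l}$ has entries of absolute value at most $1$, and all its $d\times d$ minors have absolute value at least $\kappa^d$. By Cramer's rule, at any given point of $X_\Om^\an$ we therefore have
$$
\f'+\tfrac dm\log\kappa\le g_i\f\le\f'
$$
for all but at most $d-1$ indices $i$. Choosing $\kappa$ close to $1$, and then $r$ large, we see that $\frac1r\sum_ig_i\f$ is uniformly close to $\f'$.

After a small perturbation, $\f'$ is defined over a finite Galois extension of $k$. The elements of its Galois group extend to $G$, by Lemma~\ref{lem:univ}. Averaging once more, we may thus assume that $\f'$ is Galois invariant, and hence defined by a Galois stable family of sections $(\tau'_\nu)$. Their elementary symmetric functions $e_i$ are defined over $k$, and $\max_\nu|\tau'_\nu|=\max_i|e_i|^{1/i}$. Hence $\f'\in\cH_k$.
\end{proof}

\subsection{Ground field extension}
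Let $k'/k$ be an extension of non-Archimedean fields. Mixed Monge--Amp\`ere integrals of PL functions are invariant under base change~\cite{BE}. By (E1) and (E2), the inclusion $\cH_k\subset\cH_{k'}$ thus induces an isometric embedding
$$
\cM^1_k\to\cM^1_{k'},\qquad\mu\mapsto\mu_{k'},
$$
which preserves $\jj$ and $\jj^\theta$, and is a section of the pushforward map. Its image consists of the measures that have a maximizing sequence in $\cH_k$. In particular, every measure of finite energy comes from a small subfield.

\begin{prop}\label{prop:base} For all $\mu\in\cM^1_k$ we have $\Ent(\mu_{k'})=\Ent(\mu)$, and hence $\ff(\mu_{k'})=\ff(\mu)$.
\end{prop}
\begin{proof} The inequality $\ge$ follows from $\ld_k\le\ld_{k'}$. For the converse, assume $\Ent(\mu)<\infty$, and pick $\f\in\cH_k$ and $b\ge1$. Write $\ld_{k'}$ as the increasing limit of the continuous functions lying strictly below it. By (E4) and the compactness of the space of probability measures,
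\begin{equation}\label{equ:Yosida}
\inf_{\nu\in\cM^1_{k'}}\{\Ent(\nu)+b\,\jj(\nu,\f)\}=b\sup\{\en(\p)-\en(\f)\mid\p\in\cH_{k'},\ \p<\f+\ld_{k'}/b\}.
\end{equation}
We claim that this is at most $\Ent(\mu)+b\,\jj(\mu,\f)$.

Let $k_0\subset k$ be a small non-Archimedean field of definition over which $\f$ is defined, and let $\p$ be as in~\eqref{equ:Yosida}. By compactness, the inequality $\p<\f+\ld_{k'}/b$ involves only finitely many tuples in~\eqref{equ:A}. It thus holds over a small extension of $k_0$, which we embed in a Robinson field $\Om$. Then $\p\le\f+\ld_\Om/b$, and the same holds for all translates of $\p$ under $\Aut(\Om/k_0)$.

Given $\e>0$, Lemma~\ref{lem:average} and the concavity of $\en$ yield $\p'\in\cH_{k_0}$ with $\en(\p')\ge\en(\p)-\e$ and $\p'\le\f+\ld_\Om/b+\e$. By the last assertion of Theorem~\ref{thm:Laplace}, we can replace $\ld_\Om$ here with $\ld_{k_0}$, and hence with $\ld_k$. Therefore
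$$
\en(\p)\le\jj(\mu)+\int\p'\mu+\e\le\jj(\mu)+\int\f\,\mu+\Ent(\mu)/b+2\e,
$$
which proves the claim.

Now take $b=i$ and $\f=\f^i$ with $\jj(\mu,\f^i)\le i^{-2}$. We obtain $\nu_i\in\cM^1_{k'}$ with $\Ent(\nu_i)+i\,\jj(\nu_i,\f^i)\le\Ent(\mu)+2/i$. Since the entropy is bounded below, $\nu_i\to\mu_{k'}$, and we conclude by lower semicontinuity.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem B] Let $k_0\subset k$ be a small non-Archimedean field of definition containing the countable field that defines the complex form, and embed $k_0$ in a Robinson field $\Om$. Let $k'$ be any non-Archimedean extension of $k_0$. Each measure in $\cM^1_{k'}$ comes from a small extension of $k_0$, and the latter embeds in $\Om$ over $k_0$. By Proposition~\ref{prop:base}, we get
\begin{equation}\label{equ:values}
\{(\jj(\mu),\ff(\mu))\mid\mu\in\cM^1_{k'}\}\subset\{(\jj(\mu),\ff(\mu))\mid\mu\in\cM^1_\Om\},
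\end{equation}
with equality when $k'\supset\Om$. The result now follows from Theorem~\ref{thm:transfer}, by taking first $k'=k$, and then a common extension of $k$ and $\Om$ over $k_0$.
\end{proof}

\begin{proof}[Proof of Theorem A] Coercivity follows from Theorem~B. Keep the notation of the previous proof. By Theorem~\ref{thm:inv}, there is a minimizer $\mu\in\cM^1_\Om$ fixed by $G=\Aut(\Om/k_0)$. The function $\jj(\mu,\cdot)$ is convex and $G$-invariant on $\cH_\Om$. By Lemma~\ref{lem:average}, $\mu$ therefore has a maximizing sequence in $\cH_{k_0}$, and hence comes from a measure $\mu^0\in\cM^1_{k_0}$. By Proposition~\ref{prop:base} and~\eqref{equ:values}, $\mu^0_{k'}$ is a minimizer for every extension $k'$ of $k_0$, with the same free energy. This proves (i) and (iii).

Now let $\mu\in\cM^1_k$ be any minimizer. After enlarging $k_0$, we may assume $\mu=\mu^0_k$ with $\mu^0\in\cM^1_{k_0}$. Then $\mu^0_\Om$ is a $G$-invariant minimizer. By Theorem~\ref{thm:min}, it equals $\MA(\p)$ for some $\p\in\CPSH_\Om$ with $\sup\p=0$. By uniqueness, $\p$ is $G$-invariant. Lemma~\ref{lem:average} then shows that $\p$ is a uniform limit of functions in $\cH_{k_0}$. These form a maximizing sequence for $\mu^0$, so that $\p\in\CPSH_{k_0}$ and $\mu=\MA(\p)$ over $k$.

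Finally, $\ld_{k_0}\le\ld_\Om\le C$ almost everywhere for $\mu^0_\Om$, by Theorem~\ref{thm:min}. We also have $\ld_k=\ld_{k_0}$ almost everywhere for $\mu$, since $\ld_k\ge\ld_{k_0}$ and the two functions have the same finite integral. The open set $\{\ld_k>C\}$ is thus $\mu$-negligible, which proves (ii).
\end{proof}

\begin{proof}[Proof of Theorem C] The pair $(X,L)$ is defined over a finitely generated subfield of $\C(\{t\})$. For all but countably many small $t$, evaluation at $t$ embeds this field in $\C$. Some fiber $(X_t,L_t)$ is thus a complex form of $(X,L)$, and its K-energy is coercive by~\cite{BDL20}. Hence $(X,L)$ is stable.

Pick a sequence $t_j\to0$ and an ultrafilter, and set $s_j:=s_{t_j}$. The map $h\mapsto(h(t_j))_j$ embeds $\C(\{t\})$ isometrically in $\cO$, and we choose $\Om$ so that it contains the image. Then $\Om\supset\C((t))$, and $(X_{t_j})$ is the realization of $X_\Om$.

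By (K1), the volume form $\mu_j:=\MA(\p_{t_j})$ minimizes $\ff_{t_j}$. Theorems~\ref{thm:min} and~A show that $\ff(\mu_j)/s_j$ converges to the minimum of $\ff$ over $\Om$, which is also its minimum over $\C((t))$. By~\eqref{equ:Fbound} and Theorem~\ref{thm:compact}, the sequence $(\mu_j)$ is bounded, and its weak limit is a minimizer. Proposition~\ref{prop:CC}, with $\e=0$, gives $\mu_j\le e^{O(s)}\mu_\rho$. Proposition~\ref{prop:unif} now yields (iii), and in particular $\p_{t_j}=O(s)$. Since the sequence and the ultrafilter were arbitrary, (i) and (ii) follow.
\end{proof}

\end{document}
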